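\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{examples}[thm]{Examples}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\Isom}{\operatorname{Isom}}
\title{Straightening quasi-actions on proper geodesic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which cobounded quasi-actions on proper geodesic spaces are quasi-conjugate to isometric actions on proper spaces. The only obstruction is a class in second bounded cohomology with finite dimensional orthogonal coefficients, taken modulo continuous classes. Earlier positive results need a geometric hypothesis on the space, such as hyperbolicity or tameness. As applications we classify the cobounded quasi-actions on $\R^n$, and we characterize the finitely generated groups with an unbounded quasi-action on a graph of polynomial growth. The proof uses Hrushovski's theorem on approximate subgroups.
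\end{abstract}

\section{Introduction}
\subsection{Quasi-action and isometric action}
A {\it quasi-action} of a group $G$ on a metric space $X$ assigns to each $g\in G$ an $(L,A)$-quasi-isometry $x\mapsto gx$, with $L$ and $A$ independent of $g$, so that
$$d(1x,x)\le A\qquad\text{and}\qquad d(g(hx),(gh)x)\le A .$$
It is {\it cobounded} if $X$ is a bounded neighborhood of a quasi-orbit $Gx_0$. Quasi-actions on $X$ and $Y$ are {\it quasi-conjugate} if there is a quasi-isometry $\Phi:X\to Y$ with $d(\Phi(gx),g\Phi(x))$ uniformly bounded.

A cobounded quasi-action on a geodesic space is always quasi-conjugate to an action on a Cayley graph, but this graph usually has infinite valence. We say that a quasi-action can be {\it straightened} if it is quasi-conjugate to an isometric action on a {\it proper} metric space. Many proofs of quasi-isometric rigidity depend on straightening a quasi-action, and the problem we solve is to decide when this is possible.

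It is not always possible. Let $\rho:G\to O(n)$ be a representation and $q:G\to\R^n$ a {\it quasi-cocycle}, that is, a function with
$$\Delta=\sup_{g,h}|q(g)+\rho(g)q(h)-q(gh)|<\infty .$$
Then
\begin{equation}\label{affine}
gx=\rho(g)x+q(g)
\end{equation}
is a quasi-action on $\R^n$. Margolis \cite{margolis} showed that for $n=1$ and a nontrivial quasi-morphism $q$ it cannot be straightened. We will see that every failure is caused by a bounded cocycle in a Euclidean direction.

\subsection{Euclidean normal subgroup and main result}
Locally compact groups are taken to be second countable, except in Theorems \ref{hrushovski} and \ref{fc} and the proof of Proposition \ref{triple}. A closed normal subgroup $V$ of a locally compact group $H$ is {\it Euclidean} if $V\cong\R^n$ for some $n\ge0$ and conjugation by $H$ preserves an inner product on $V$. We fix such an inner product, put $Q=H/V$, and write $\rho$ for the resulting representation of $H$, or of $Q$, on $V$. Inside $V$ we often use additive notation.

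\begin{definition}
A {\it Euclidean triple} $(H,V,f)$ for $G$ consists of such a pair $(H,V)$ and a map $f:G\to H$ such that $f(1)=1$, the set $f(G)V$ is dense in $H$, and the elements
$$c(g,h)=f(g)f(h)f(gh)^{-1}$$
form a bounded subset of $V$. The triple is a {\it model} if $H$ is compactly generated and $H=f(G)C$ for some compact set $C$.
\end{definition}

The map $f$ induces a homomorphism $\bar f:G\to Q$. Thus $G$ acts orthogonally on $V$, and associativity in $H$ says that $c$ is a bounded 2-cocycle. Balls about $0$ in $V$ are invariant under conjugation. So for a model the formula $gx=f(g)x$ defines a cobounded quasi-action on $H$, equipped with the word metric of a compact generating set.

\begin{thm}\label{main}
Every cobounded quasi-action of a group $G$ on a proper geodesic space is quasi-conjugate to the quasi-action of a model $(H,V,f)$. For any such model, the quasi-action can be straightened if and only if
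$$[c]=0\quad\text{in}\quad H^2_b(G;V)\big/\bar f^*H^2_{cb}(Q;V).$$
\end{thm}

Here $H^2_{cb}$ is continuous bounded cohomology. In particular, a proper geodesic space with a cobounded quasi-action is quasi-isometric to a locally compact group.

The existence of a Euclidean triple rests on a deep theorem of Hrushovski \cite{hrushovski}. The Euclidean form of the error and its relation to bounded cohomology also appear in his paper, and were developed by Machado \cite{machado} in his work on approximate lattices. Besides applying this theory to quasi-actions, we have two things to prove. The triple need not be cobounded, and Lemma \ref{cobounded} corrects this. Also, $[c]$ itself depends on the model (Example \ref{two}), and Proposition \ref{obstruction} identifies the part of it that is an obstruction.

Theorem \ref{main} tells us exactly on which spaces straightening can fail.

\begin{cor}\label{spaces}
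A proper geodesic space has a cobounded quasi-action that cannot be straightened if and only if it is quasi-isometric to a compactly generated locally compact group with a nonzero Euclidean normal subgroup.
\end{cor}

On Euclidean space itself we obtain analogues of the first two Bieberbach theorems.

\begin{cor}\label{euclid}
\begin{enumerate}[(i)]
\item Every cobounded quasi-action on $\R^n$ is quasi-conjugate to one of the form \eqref{affine}.
\item Two cobounded quasi-actions of this form, given by $(\rho,q)$ and $(\rho',q')$, are quasi-conjugate if and only if there is $T\in GL_n(\R)$ with $T\rho=\rho'T$ and $q'-Tq$ bounded.
\item Such a quasi-action can be straightened if and only if $q$ is at bounded distance from a cocycle.
\end{enumerate}
\end{cor}

The last application does not require coboundedness.

\begin{cor}\label{growth}
A finitely generated group has a quasi-action with unbounded quasi-orbits on a connected graph of polynomial growth if and only if it has an unbounded quasi-cocycle in a finite dimensional orthogonal representation.
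\end{cor}

The three corollaries are proved in Section \ref{s:app}.

\begin{examples}
\leavevmode
\begin{itemize}
\item If $H^2_b(G;V)=0$ for all finite dimensional orthogonal representations $V$, then every cobounded quasi-action of $G$ on a proper geodesic space can be straightened. This applies to amenable groups, to $SL_m(\Z)$ for $m\ge3$ \cite{bm}, and to wreath products $\Gamma\wr\Z$ \cite{monod}.
\item A lattice in a connected simple Lie group of real rank at least two with finite center has no unbounded quasi-cocycles in orthogonal representations \cite{bm}. Hence all its quasi-actions on Euclidean spaces, of any dimension and with any constants, have bounded quasi-orbits.
\end{itemize}
\end{examples}

\subsection{Known cases for particular spaces}
Cobounded quasi-actions were known to straighten on the following spaces.
\begin{itemize}
\item Symmetric spaces of noncompact type. This goes back to Sullivan and Tukia. See Kleiner--Leeb \cite{kl} for the general statement and its history.
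\item Bushy trees of bounded valence, by Mosher--Sageev--Whyte \cite{msw}.
\item Proper non-elementary hyperbolic spaces, cocompact proper geodesic spaces with at least three points in the Morse boundary, and more generally tame spaces, by Margolis \cite{margolis}.
\end{itemize}
In the first two cases more is true, since the new space is again a symmetric space or a tree.

Tameness means that an $(L,A)$-quasi-isometry at finite distance from the identity is at a distance bounded in terms of $L$ and $A$. A group with a Euclidean normal subgroup $V\ne0$ is not tame, as the left translations by elements of $V$ show. So Corollary \ref{spaces} recovers straightening on tame proper geodesic spaces. We know of no earlier general result for spaces that are not tame.

\section{Euclidean triples from quasi-actions}

Given a quasi-action on $X$, fix $x_0\in X$ and put $|g|=d(x_0,gx_0)$. A subset of $G$ is {\it bounded} if $|\cdot|$ is bounded on it. Up to uniform multiplicative and additive constants, $|g^{-1}h|$ agrees with $d(gx_0,hx_0)$. Hence products and inverses of bounded sets are bounded.

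A symmetric set $\Lambda\ni1$ is an {\it approximate subgroup} if finitely many left translates of $\Lambda$ cover $\Lambda^2$. In the next lemma ``sufficiently large'' means containing $\{g:|g|\le r\}$ for a suitable $r$. The lemma is standard; the homomorphism in (iii) is Margolis's {\it topological completion}.

\begin{lemma}\label{basic}
Let $G$ quasi-act on a space $X$ that is quasi-isometric to a geodesic space, and let $\Lambda$ be a sufficiently large bounded symmetric set.
\begin{enumerate}[(i)]
\item If $X$ is proper, then $\Lambda$ is an approximate subgroup.
\item If the quasi-action is cobounded, then $\Lambda$ generates $G$ and $g\mapsto gx_0$ is a quasi-conjugacy from $(G,d_\Lambda)$ to $X$. So two such quasi-actions with the same bounded sets are quasi-conjugate.
\item A cobounded quasi-action can be straightened if and only if there is a homomorphism $\phi$ from $G$ to a locally compact group $P$ such that a set $T\subset G$ is bounded exactly when $\phi(T)$ is relatively compact.
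\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cover $\Lambda^2x_0$ by finitely many sets of diameter at most 1. If $gx_0$ and $hx_0$ lie in the same one, then $h\in g\Lambda$.

(ii) This is the Milnor--\v Svarc argument. Join $x_0$ to $gx_0$ by a chain of $O(|g|+1)$ uniformly bounded steps, and move each point of the chain into $Gx_0$. This writes $g$ as a product of $O(|g|+1)$ elements of $\Lambda$. The opposite estimate holds because $d(gx_0,(gs)x_0)$ is uniformly bounded for $s\in\Lambda$. For the last sentence use the same $\Lambda$ for both quasi-actions.

(iii) Given an isometric action on a proper space $Y$, take $P=\Isom(Y)$, which is locally compact and acts properly. Conversely, we may assume that $\phi(G)$ is dense in $P$. Then $\phi(\Lambda)$ and a compact neighborhood of 1 generate $P$. Every compactly generated locally compact group has a continuous, proper, cocompact isometric action on a proper geodesic space \cite[\S4.C]{ch}. Restrict this action to $G$ and apply (ii).
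\end{proof}

We use the following two results.

\begin{thm}[{\cite[Theorem 4.2]{hrushovski}}]\label{hrushovski}
Let $G$ be generated by an approximate subgroup $\Lambda$. There are a locally compact group $H$, a compact conjugation invariant set $K\subset H$, and a map $f:G\to H$ with $f(1)=1$ and $f(gh)\in f(g)f(h)K$, such that each $f(\Lambda^m)$ is relatively compact and the preimage of each compact set lies in some $\Lambda^m$.
\end{thm}

\begin{thm}\label{fc}
Suppose a compact conjugation invariant subset of a locally compact group $N$ generates a dense subgroup. Then $N$ has a compact normal subgroup $W$ with $N/W\cong\R^a\times\Z^b$.
\end{thm}

Theorem \ref{fc} combines two known facts. In a compactly generated locally compact group, the elements with relatively compact conjugacy class form a closed subgroup (Wu--Yu and Trofimov; see \cite[\S2]{cornulier}). In our case this subgroup is all of $N$, and the conclusion is then \cite[Theorem 3.20]{gm}.

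Call a Euclidean triple {\it adapted} to $\Lambda$ if $f(T)$ is relatively compact exactly when $T$ lies in some $\Lambda^m$. The next proposition is essentially contained in \cite[\S5]{hrushovski} and \cite{machado}. We include the deduction because we need $f$ to be defined on all of $G$.

\begin{prop}\label{triple}
If an approximate subgroup $\Lambda$ generates $G$, then there is a Euclidean triple adapted to $\Lambda$. In any such triple $H$ is compactly generated.
\end{prop}

\begin{proof}
Take $H,K,f$ from Theorem \ref{hrushovski}, and let $N$ be the closure of $\langle K\rangle$. The subgroup $W$ of Theorem \ref{fc} is the largest compact subgroup of $N$, so it is normal in $H$. After dividing by $W$ we have $N=\R^a\times\Z^b\subset V:=\R^{a+b}$.

Conjugation on $N$ extends to a continuous linear action of $H$ on $V$, which is trivial on $N$. This action preserves the compact spanning set $K$. It is therefore bounded, and it preserves an inner product. The set $\{(-x,x):x\in N\}$ is a closed normal subgroup of $V\rtimes H$. Both $V$ and $H$ embed in the quotient as closed subgroups, and the two copies of $N$ are identified there. Replace $H$ by this quotient. Now $V$ is a Euclidean normal subgroup and $c$ takes values in $K^{-1}\subset V$.

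Next replace $H$ by the closure of the subgroup $f(G)V$. It is generated by $f(\Lambda)$, the unit ball of $V$, and any compact neighborhood of 1. This also proves the second sentence of the proposition. Finally, by the Kakutani--Kodaira theorem, $H$ becomes second countable after dividing by a compact normal subgroup, which necessarily meets $V$ trivially. None of these steps changes which sets $f(T)$ are relatively compact.
\end{proof}

\section{Coboundedness and straightening}

An adapted triple need not be a model. For instance, it remains adapted if we replace $H$ and $V$ by $H\times\R$ and $V\times\R$. We first show that coboundedness fails only when part of $V$ can be discarded. We then turn to the obstruction.

\subsection{Detecting coboundedness}

Let $(H,V,f)$ be a Euclidean triple. Fix a closed ball $B\subset V$ about $0$ containing the values of $c$, and a compact symmetric neighborhood $U$ of $1$ in $H$. We have $xB=Bx$ for all $x\in H$, and likewise for every ball about $0$. Therefore
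$$f(g)f(h)\in f(gh)B\qquad\text{and}\qquad f(g)^{-1}\in f(g^{-1})B .$$
For a compact set $C\subset H$ let $\Sigma(C)=V\cap f(G)C$, and put $\Sigma=\Sigma(U)$.

\begin{lemma}\label{sigma}
Each $\Sigma(C)$ lies in a bounded neighborhood of $\Sigma$.
\end{lemma}

\begin{proof}
Since $f(G)V$ is dense, the interiors of the sets $f(g)Uv$ with $g\in G$ and $v\in V$ cover $H$. So $C\subset\bigcup_i f(g_i)UB'$ for finitely many $g_i$ and some ball $B'$ about $0$. It follows that $f(G)C\subset f(G)UBB'$, and hence $\Sigma(C)\subset\Sigma+B+B'$.
\end{proof}

Let $\D$ be the set of limits of sequences $v_k/|v_k|$ with $v_k\in\Sigma$ and $|v_k|\to\infty$. This is a closed subset of the unit sphere, possibly empty. By Lemma \ref{sigma} it also contains the corresponding limits for every $\Sigma(C)$. Let $E$ be the linear span of $\D$.

Part (iii) below uses the extremal argument of Bestvina--Bromberg--Fujiwara \cite[\S3.2]{bbf}, with distance to a target minimized where they maximize a norm. The statement is related to Schreiber's theorem on approximate subgroups of $\R^n$ \cite{schreiber}.

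\begin{lemma}\label{cobounded}
\begin{enumerate}[(i)]
\item The set $\D$ is invariant under $\rho(H)$ and under $-1$. In particular $E$ and $E^\perp$ are normal in $H$.
\item For each compact $C\subset H$ the set $f(G)\cap E^\perp C$ is relatively compact.
\item If $E=V$, then $H=f(G)C$ for some compact $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Conjugation by $f(g)$ carries $\Sigma$ into $\Sigma(BUf(g)^{-1})$. So $\D$ is invariant under the group $\rho(f(G))$, and hence under its closure, which contains $\rho(H)$. If $v=f(g)u\in\Sigma$ with $u\in U$, then
$$-\rho(u)v=uv^{-1}u^{-1}=f(g)^{-1}u^{-1}\in\Sigma(BU).$$
Passing to a subsequence, we find for each $d\in\D$ some $u\in U$ with $-\rho(u)d\in\D$. Thus $-d\in\D$.

(ii) Suppose $f(g)=vx$ with $v\in E^\perp$ and $x\in C$. Then $v\in\Sigma(C^{-1})\cap E^\perp$. This set is bounded, since $\D$ does not meet $E^\perp$.

(iii) We have $H=f(G)VU$, so we may assume $V\ne0$. Choose $D$ so that $\Sigma(BU^2)$ lies in the $D$-neighborhood of $\Sigma$. As $\D$ is symmetric and spans $V$, each unit vector has positive inner product with some element of $\D$. By compactness of the sphere there is a finite set $S\subset\Sigma$ such that, for every unit vector $e$, some $w\in S$ satisfies $\langle w,e\rangle>D+3$. Put $R=\max_{w\in S}|w|^2$.

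Let $x\in V$. Choose $s=f(g)u\in\Sigma$, with $u\in U$, so that $y=x-s$ satisfies $|y|\le d(x,\Sigma)+1$. Suppose $|y|>R$. Pick $w=f(h)u'\in S$, with $u'\in U$, so that $z=\rho(u)^{-1}w$ satisfies $\langle z,y/|y|\rangle>D+3$. Then
$$s+z=f(g)u\cdot u^{-1}wu=f(g)f(h)u'u\in\Sigma(BU^2).$$
Therefore
$$d(x,\Sigma)\le|y-z|+D\le|y|-\Big\langle z,\frac y{|y|}\Big\rangle+\frac{|z|^2}{2|y|}+D<|y|-2,$$
contrary to the choice of $s$. So $|y|\le R$, and $V\subset f(G)UB_R$ where $B_R$ is the closed ball of radius $R$. It follows that $H=f(G)VU\subset f(G)BUB_RU$.
\end{proof}

\begin{prop}\label{model}
If an approximate subgroup $\Lambda$ generates $G$, then there is a model adapted to $\Lambda$.
\end{prop}

\begin{proof}
By Proposition \ref{triple} we can choose an adapted triple with $\dim V$ as small as possible. By parts (i) and (ii) of Lemma \ref{cobounded}, dividing $H$ and $V$ by $E^\perp$ gives another adapted triple. So $E=V$, and part (iii) applies.
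\end{proof}

\subsection{Detecting the obstruction and proof of Theorem \ref{main}}

A continuous class on $Q$ can be removed by changing the multiplication in $H$. For the converse we extend $c$ to a topological completion, and then push it down to $Q$ by averaging in the Euclidean directions.

\begin{prop}\label{obstruction}
The quasi-action of a model $(H,V,f)$ can be straightened if and only if $[c]\in\bar f^*H^2_{cb}(Q;V)$.
\end{prop}

\begin{proof}
The bounded sets of this quasi-action are the sets $T$ with $f(T)$ relatively compact.

Suppose first that $c=\bar f^*\beta+\delta b$, where $b:G\to V$ is bounded and $\beta$ is a bounded continuous 2-cocycle on $Q$. Subtracting the coboundary of a constant, we may assume $\beta(1,\cdot)=\beta(\cdot,1)=0$. By the cocycle identity,
$$x*y=\beta(\bar x,\bar y)^{-1}xy$$
is another topological group structure on the space $H$. Here $\bar x$ is the image of $x$ in $Q$. The map $\phi(g)=b(g)^{-1}f(g)$ satisfies
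$$\phi(g)\phi(h)\phi(gh)^{-1}=(c-\delta b)(g,h)=\beta(\bar f(g),\bar f(h)),$$
so it is a homomorphism to $(H,*)$. Since $b$ is bounded, $\phi(T)$ is relatively compact if and only if $f(T)$ is. By Lemma \ref{basic}(iii) the quasi-action can be straightened.

Conversely, let $\phi:G\to P$ be as in Lemma \ref{basic}(iii). Replace $P$ by the closure of $(\phi,\bar f)(G)$ in $P\times Q$. Then $\phi(G)$ is dense in $P$, and there is a continuous homomorphism $\pi:P\to Q$ with $\pi\phi=\bar f$. The image of $\pi$ is dense, but it need not be closed.

\smallskip
{\it Step 1: extending $c$ to $P$.}
Let $Z\subset P\times H$ be the closure of the graph $\{(\phi(g),f(g)):g\in G\}$. The maps $\phi$ and $f$ send the same subsets of $G$ to relatively compact sets, so both coordinate projections are proper on $Z$. In particular $Z\to P$ is onto. Its fiber $Z_x\subset H$ over $x$ is a compact subset of the coset $\pi(x)$ of $V$, and
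$$Z_xZ_y\subset BZ_{xy}.$$
If $z,z'\in Z_x$ and $z''\in Z_{x^{-1}}$, then $zz''$ and $z'z''$ lie in the bounded set $BZ_1\subset V$. So $z'z^{-1}$ is bounded independently of $x$.

Choose a Borel map $F:P\to H$ with $F(x)\in Z_x$. Preimages of compact sets under $F$ are relatively compact, and
$$c_F(x,y)=F(x)F(y)F(xy)^{-1}$$
is a bounded Borel cocycle with values in $V$. The function $F(\phi(g))f(g)^{-1}$ is bounded in $V$, so $[\phi^*c_F]=[c]$ in $H^2_b(G;V)$.

\smallskip
{\it Step 2: averaging measures.}
We construct probability measures $\mu^\epsilon_t$ on $P$, for $t\in Q$ and $0<\epsilon\le1$, with the following properties in the total variation norm:
\begin{enumerate}[(a)]
\item $\|a_*\mu^\epsilon_t-\mu^\epsilon_{\pi(a)t}\|\to0$ as $\epsilon\to0$, for each $a\in P$ and $t\in Q$;
\item the maps $t\mapsto\mu^\epsilon_t$ form an equicontinuous family.
\end{enumerate}
Let $\sigma:Q\to H$ be a Borel section taking compact sets to relatively compact sets. Write $F(x)=v(x)\sigma(\pi(x))$ with $v(x)\in V$, and put $w(x)=|v(x)|$. Then
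$$v(ax)=\rho(\pi(a))v(x)-c_F(a,x)+F(a)\sigma(\pi(x))\sigma(\pi(ax))^{-1}.$$
So for $a\in P$ and compact $C\subset Q$ there is a constant $M$ with
\begin{equation}\label{lip}
|w(ax)-w(x)|\le M\qquad\text{whenever }\pi(x)\in C.
\end{equation}

The image under $F$ of $\{x:\pi(x)\in C,\ w(x)\le r\}$ is covered by $O(r^{\dim V})$ left translates of a fixed compact set. If $F(x)$ and $F(x')$ lie in the same translate, then $F(x^{-1}x')$, and hence $x^{-1}x'$, lies in a fixed compact set. So the set in question has left Haar measure $O(r^{\dim V})$ as $r\to\infty$, and
$$m_\epsilon(C)=\int_{\pi^{-1}(C)}e^{-\epsilon w(x)}\,dx<\infty .$$
Let $O\subset Q$ be nonempty, open and relatively compact. Then $m_\epsilon(O)>0$, and finitely many sets $\pi(a_i)O$ cover $C$. By \eqref{lip},
\begin{equation}\label{doubling}
m_\epsilon(C)\le M'm_\epsilon(O)\qquad\text{with $M'$ independent of $\epsilon$.}
\end{equation}

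Fix a continuous compactly supported function $\chi\ge0$ on $Q$ with $\chi(1)>0$. Let $\mu^\epsilon_t$ be the normalization of
$$\nu^\epsilon_t=\chi(\pi(x)^{-1}t)\,e^{-\epsilon w(x)}\,dx .$$
By \eqref{lip}, the densities of $a_*\nu^\epsilon_t$ and $\nu^\epsilon_{\pi(a)t}$ differ by a factor between $e^{-\epsilon M}$ and $e^{\epsilon M}$, where $M$ depends only on $a$ and $t$. This gives (a).

For (b), fix $t$. There are $C$, $O$ and $\kappa>0$, independent of $\epsilon$, such that $\|\nu^\epsilon_t\|\ge\kappa\,m_\epsilon(O)$ and, for $t'$ near $t$,
$$\|\nu^\epsilon_{t'}-\nu^\epsilon_t\|\le m_\epsilon(C)\sup_{s\in Q}|\chi(st')-\chi(st)| .$$
Now (b) follows from \eqref{doubling} and the uniform continuity of $\chi$.

\smallskip
{\it Step 3: descending to $Q$.}
Pass to the homogeneous form of $c_F$,
$$\gamma(x_0,x_1,x_2)=\rho(\pi(x_0))\,c_F(x_0^{-1}x_1,x_1^{-1}x_2).$$
Below, limits are taken along a fixed ultrafilter with $\epsilon\to0$. Define
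$$\beta(t_0,t_1,t_2)=\lim\iiint\gamma(y_0,y_1,y_2)\,d\mu^\epsilon_{t_0}(y_0)\,d\mu^\epsilon_{t_1}(y_1)\,d\mu^\epsilon_{t_2}(y_2).$$
This is bounded and satisfies the homogeneous cocycle identity. It is continuous by (b). By (a) it is equivariant under $\pi(P)$, and hence under $Q$. So it defines a class in $H^2_{cb}(Q;V)$. In the same way,
$$b(x_0,x_1)=\lim\iint\big(\gamma(x_0,y_0,y_1)-\gamma(x_0,x_1,y_1)\big)\,d\mu^\epsilon_{\pi(x_0)}(y_0)\,d\mu^\epsilon_{\pi(x_1)}(y_1)$$
is bounded and $P$-equivariant.

Evaluate the cocycle $\gamma$ on the boundary of the triangulated prism with ends $(x_0,x_1,x_2)$ and $(y_0,y_1,y_2)$. Integrating in the $y_i$ and taking the limit gives $\delta b=\pi^*\beta-\gamma$. Pulling back by $\phi$, we get $[c]=\bar f^*[\beta]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{basic} there is a generating approximate subgroup $\Lambda$ such that the bounded sets are the subsets of the powers of $\Lambda$. Proposition \ref{model} gives a model whose quasi-action has the same bounded sets. By Lemma \ref{basic}(ii) the two quasi-actions are quasi-conjugate. The second statement is Proposition \ref{obstruction}.
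\end{proof}

\begin{example}\label{two}
Let $\Gamma$ be the fundamental group of a closed orientable surface of genus at least two, with standard generators $a_i,b_i$. Recall that every class in $H^2(\Gamma;\R)$ is bounded.

(1) Continuous classes have to be divided out. Let $H$ be the set $\R\times\Gamma$ with the multiplication given by a normalized bounded cocycle representing the Euler class. Let $G$ be the direct product $\R\times\Gamma$, and let $f$ be the identity map. Then $[c]\ne0$ in $H^2_b(G;\R)$. Yet the quasi-action has the same bounded sets as the action of $G$ on $\R\times\mathbb H^2$.

(2) The obstruction need not come from a quasi-cocycle. Let $V$ be the center of the real Heisenberg group, and let $H$ be the preimage of $Q=\Z^2\subset\R^2$. Let $\bar f:\Gamma\to\Z^2$ send $a_1,b_1$ to a basis and the other generators to $0$. The extension class pulls back to a nonzero class in $H^2(\Gamma;\R)$. As this class is bounded, $\bar f$ has a lift $f$ with $c$ bounded.

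The elements $f([a_1^k,b_1^k])\in V$ have norm $k^2+O(1)$, so $(H,V,f)$ is a model by Lemma \ref{cobounded}(iii). Here $H^2_b(\Z^2;\R)=0$, and $[c]$ is nonzero even in ordinary cohomology. So this quasi-action of $\Gamma$ on the Heisenberg group cannot be straightened.
\end{example}

\section{Euclidean directions and polynomial growth}\label{s:app}

We need one more fact about quasi-cocycles. Let $q$ be a quasi-cocycle for $\rho:G\to O(V)$, with $V$ finite dimensional and, after a bounded change, $q(1)=0$. It gives a Euclidean triple with
$$H=V\rtimes\overline{\rho(G)},\qquad f(g)=(q(g),\rho(g)),\qquad c=\delta q .$$
Take $U$ to be the product of the unit ball and $\overline{\rho(G)}$. Then $\Sigma$ is the union of the unit balls about the points of $q(G)$. So $\D$ is the set of limit directions of $q(G)$, and as before $E$ is its span.

\begin{prop}\label{subspace}
The set $q(G)$ is at finite Hausdorff distance from the invariant subspace $E$.
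\end{prop}

\begin{proof}
The orthogonal projection of $q$ to an invariant subspace is a quasi-cocycle with defect at most $\Delta$. The limit directions of the projection to $E$ include $\D$. By Lemma \ref{cobounded}(iii), the image of this projection is within bounded distance of every point of $E$. It remains to show that the projection to $E^\perp$ is bounded.

Otherwise the projection $q_0$ to some irreducible summand $E_0\subset E^\perp$ is unbounded. By Lemma \ref{cobounded}, its limit directions span $E_0$, and $q_0(G)$ is within bounded distance of every point of $E_0$. So there is a finite set $S\subset G$ such that, for every unit vector $e\in E_0$, some $s\in S$ satisfies $\langle q_0(s),e\rangle\ge\Delta+1$.

Given $g\in G$, choose a unit vector $e\in E_0$ with $\langle q_0(g),e\rangle=|q_0(g)|$, and choose $s\in S$ for the vector $\rho(g)^{-1}e$. Then
$$|q_0(gs)|\ge\langle q_0(g)+\rho(g)q_0(s),e\rangle-\Delta\ge|q_0(g)|+1 .$$
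By induction there are $g_k\in S^k$ with $|q_0(g_k)|\ge k$. On the other hand $|q(g_k)|=O(k)$. So some element of $\D$ has a nonzero component in $E_0$, which is impossible.
\end{proof}

\begin{example}
Let $G$ be acylindrically hyperbolic without nontrivial finite normal subgroups, and let $\rho:G\to O(n)$ be irreducible. By \cite{bbf}, the quasi-cocycles form an infinite dimensional space modulo cocycles and bounded functions. By Proposition \ref{subspace} and Corollary \ref{euclid}(iii), each nonzero element of this space gives a cobounded quasi-action on $\R^n$ that cannot be straightened.
\end{example}

For spaces of polynomial growth we use Losert's extension of Gromov's theorem.

\begin{thm}[\cite{losert}]\label{losert}
Let $H$ be a compactly generated locally compact group of polynomial growth. There is a continuous homomorphism $H\to N\rtimes K$ with compact kernel and closed cocompact image, where $N$ is a simply connected nilpotent Lie group and $K$ is a compact group of automorphisms of $N$.
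\end{thm}

\begin{lemma}\label{poly}
Let an approximate subgroup $\Lambda$ generate $G$, and suppose that $\Lambda^k$ is covered by $O(k^d)$ left translates of $\Lambda$. Then $(G,d_\Lambda)$ is quasi-isometric to a simply connected nilpotent Lie group $N$, and $G$ has a cobounded quasi-action of the form \eqref{affine} on $N/[N,N]$. If $N$ is abelian, the bounded sets of this quasi-action are the subsets of the powers of $\Lambda$.
\end{lemma}

\begin{proof}
Let $(H,V,f)$ be a model adapted to $\Lambda$. By Lemma \ref{basic}(ii), the map $f:(G,d_\Lambda)\to H$ is a quasi-isometry. So the ball of radius $k$ in $H$ is covered by $O(k^d)$ left translates of a fixed compact set, and Theorem \ref{losert} applies. In particular $H$ is quasi-isometric to $N$.

Give $N/[N,N]$ a $K$-invariant inner product. We obtain a continuous cocompact isometric action $\psi$ of $H$ on this Euclidean space, which is proper if $N$ is abelian. Each $v\in V$ has a relatively compact conjugacy class. By cocompactness $\psi(v)$ has bounded displacement, so it is a translation.

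Thus the isometries $\psi(c(g,h))$ are translations of uniformly bounded length. It follows that the linear part of $\psi(f(g))$ is a representation of $G$, and that the translational part is a quasi-cocycle. This quasi-action is cobounded because $H=f(G)C$ with $C$ compact. The last statement follows from the properness of $\psi$.
\end{proof}

The covering hypothesis holds when $G$ quasi-acts on a connected graph of polynomial growth and $\Lambda$ is a sufficiently large bounded symmetric generating set. Indeed, $\Lambda^kx_0$ lies in a ball of radius $O(k)$, and $d(gx_0,hx_0)\le1$ implies $h\in g\Lambda$.

\begin{proof}[Proof of Corollary \ref{growth}]
Given a quasi-action with unbounded quasi-orbits, choose such a $\Lambda$ containing a finite generating set. Each $\Lambda^k$ is bounded, so $(G,d_\Lambda)$ has infinite diameter. The group $N$ of Lemma \ref{poly} is then nontrivial, and so is $N/[N,N]$. Hence the resulting quasi-cocycle is unbounded. For the converse, transport \eqref{affine} to the Cayley graph of $\Z^n$.
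\end{proof}

\begin{proof}[Proof of Corollary \ref{euclid}]
(i) Transport the quasi-action to the Cayley graph of $\Z^n$ and apply Lemma \ref{poly}. The group $N$ is quasi-isometric to $\R^n$. The graded Lie algebra of $N$ is a quasi-isometry invariant \cite{pansu}, so $N\cong\R^n$. Now apply Lemma \ref{basic}(ii).

(ii) A map $T$ as in the statement is a quasi-conjugacy. Conversely, if the quasi-actions are quasi-conjugate, then $q$ and $q'$ are bounded on the same sets. By Proposition \ref{subspace}, the image of $(q,q')$ is at finite Hausdorff distance from an invariant subspace $E\subset\R^n\oplus\R^n$. By coboundedness $E$ projects onto both summands. Since the bounded sets agree, it meets each summand trivially. So $E$ is the graph of the required map $T$.

(iii) For the triple associated with $(\rho,q)$, the group $Q=\overline{\rho(G)}$ is compact, so $H^2_{cb}(Q;\R^n)=0$. By Proposition \ref{obstruction} the obstruction is $[\delta q]$. This vanishes exactly when $q$ is at bounded distance from a cocycle.
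\end{proof}

\begin{proof}[Proof of Corollary \ref{spaces}]
If a cobounded quasi-action cannot be straightened, then its model has $V\ne0$ by Theorem \ref{main}.

Conversely, let $H$ be compactly generated with a Euclidean normal subgroup $V\ne0$. Take a compact symmetric generating neighborhood $U$ of $1$ and a finite set $S$ with $U^2\subset SU$. By induction $H=\langle S\rangle U$. Let $\phi:F\to\langle S\rangle$ be a surjection from a free group of finite rank. Replace $H$ by the closure of $\phi(F)V$, which is cocompact in $H$ and so is quasi-isometric to it.

Choose $e\ne0$ in $V$, and a quasi-morphism $\theta:F_2\to\R$ with $\theta(b^{-1})=-\theta(b)$ that is not at bounded distance from a homomorphism \cite{brooks}. Following Rolli \cite{rolli}, define $f$ on normal forms in $G=F*F_2$ by
$$f(a_1b_1\cdots a_kb_k)=\phi(a_1)\,(\theta(b_1)e)\cdots\phi(a_k)\,(\theta(b_k)e).$$
When two normal forms are multiplied, the images of syllables that cancel also cancel, and at most one further pair of syllables merges. So $c(g,h)$ is either trivial or conjugate to $(\theta(b)+\theta(b')-\theta(bb'))e$ for some $b,b'\in F_2$. Thus $(H,V,f)$ is a model.

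The homomorphism $\bar f$ is trivial on $F_2$, so every class in $\bar f^*H^2_{cb}(Q;V)$ restricts to zero there. But $[c]$ restricts to $[\delta\theta]e\ne0$. By Proposition \ref{obstruction}, this quasi-action cannot be straightened.
\end{proof}

\end{document}
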